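\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathsf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title[Volume asymptotics in first passage percolation]{First passage percolation on acylindrically hyperbolic groups: volume asymptotics and coalescence}
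\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For first passage percolation on a regular tree, the number of vertices reached by time $t$ is asymptotic to a random multiple of $e^{\alpha t}$, by classical theorems on branching processes. We prove an analogue for every Cayley graph of a finitely generated acylindrically hyperbolic group. The weights may follow any non-constant law on $(0,\infty]$ whose finite edges are supercritical. The normalized volume converges in every $L^q$, $q<\infty$, if the law is non-arithmetic, and it converges along arithmetic progressions otherwise. This covers the chemical distance of Bernoulli percolation in the whole supercritical phase. For the proof, we attach a finite Bowen-Margulis-Sullivan measure to the random metric and show that its typical geodesic rays coalesce.
\end{abstract}

\maketitle
\tableofcontents

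\section{Introduction}

Give the edges of a regular tree independent random lengths with a common non-lattice law. The number of vertices within distance $t$ of the root is then asymptotic to $We^{\alpha t}$ for a random variable $W$ (\cite{Nerman}, see \cite{KS} for discrete time). For the fundamental group of a closed negatively curved manifold, Margulis \cite{Margulis} showed that the number of orbit points in a ball of radius $t$ is asymptotic to $ce^{\alpha t}$. Roblin \cite{Roblin} derived the same formula in $\operatorname{CAT}(-1)$ spaces from the finiteness and mixing of the Bowen-Margulis-Sullivan measure.

The first theorem rests on the independence of subtrees, and the others rest on curvature. Random lengths on the Cayley graph of a surface group offer neither. In this paper we show that the asymptotic formula holds nevertheless, for a much larger class of groups.

Let $\Ga$ be a group with a finite symmetric generating set $S$, and let $E$ be the edge set of its Cayley graph. Let $\mu$ be a probability measure on $(0,\infty]$, and let $\om=(\om(e))_{e\in E}$ have law $\PP=\mu^{E}$. The {\it time} $\om(\pi)$ of a path $\pi$ is the sum of its weights, and $T(x,y)$ is the infimum of the times of paths from $x$ to $y$. The connected components of the subgraph of finite edges are called {\it clusters}. We study
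$$B(t)=\{a\in\Ga: T(1,a)\le t\}\quad\text{and}\quad V(t)=\#B(t).$$
Let $p_c$ be the critical probability of bond percolation on the Cayley graph. Let $\La<\R$ be the group generated by the finite points of $\operatorname{supp}\mu$. We call $\mu$ {\it arithmetic} if $\La$ is cyclic.

\subsection*{Acylindrically hyperbolic groups}
A group is {\it acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osin}. Examples are non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\operatorname{Out}(F_n)$ for $n\ge2$. These groups are non-amenable, so $p_c<1$.

\begin{theorem}[Volume asymptotics]\label{thm.main}
Let $\Ga$ be an acylindrically hyperbolic group with any finite symmetric generating set. Suppose that $\mu$ is not a point mass and that $\mu((0,\infty))>p_c$. There exists $\alpha>0$ such that the following limits exist in $L^q(\PP)$ for all $1\le q<\infty$.
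\begin{enumerate}
\item If $\mu$ is non-arithmetic, then
$$\lim_{t\to\infty}e^{-\alpha t}V(t)=W.$$
\item If $\mu$ is arithmetic, then there is a positive $\tau\in\La$ such that for each $t\ge0$,
$$\lim_{n\to\infty}e^{-\alpha(t+n\tau)}V(t+n\tau)=W_t.$$
\end{enumerate}
Each limit is almost surely positive on the event that the cluster of $1$ is infinite.
\end{theorem}

In particular, $\E V(t)\sim ce^{\alpha t}$ with $c>0$ in case (1). There is no moment or continuity assumption on $\mu$. The law $\mu=p\delta_1+(1-p)\delta_\infty$ gives the following.

\begin{corollary}[Chemical balls]\label{cor.perc}
Consider Bernoulli bond percolation with $p_c<p<1$ on such a Cayley graph. Let $V(n)$ be the number of vertices joined to $1$ by an open path of length at most $n$. There are $\alpha>0$ and an integer $\tau\ge1$ such that $e^{-\alpha n}V(n)$ converges in every $L^q$, $q<\infty$, along each residue class modulo $\tau$. The limits are almost surely positive when the cluster of $1$ is infinite.
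\end{corollary}

On $\Z^d$, volume asymptotics follow from the shape theorem \cite{CD}. Under exponential growth such a theorem is too weak, since an error $o(t)$ in the radius may change the volume by an unbounded factor. For hyperbolic groups, Benjamini-Tessera \cite{BT} found bi-infinite geodesics. Basu-Mj \cite{BM} proved the existence of velocities and the coalescence of geodesics, for a class of continuous laws with light tails.

The closest earlier result is due to Hutchcroft \cite{Hutchcroft}. For Bernoulli percolation on non-amenable transitive graphs, he bounded the volume of chemical balls above and below by multiples of $e^{\alpha n}$ when $p_c<p<p_{2\to2}$. This range lies inside the non-uniqueness phase. We are not aware of a published asymptotic formula on any one-ended non-amenable group. Even the word metric of an acylindrically hyperbolic group need not be hyperbolic; see \cite{Choi} and \cite{DY} for counting results in that deterministic setting.

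\begin{remark}
The period $\tau$ need not generate $\La$. Take $\Z/2*\Z/3$ with its usual generators and weights in $\{3,5\}$. Then $T$-geodesics are word geodesics, so $T(1,a)$ has the parity of the word length of $a$. There are $c_k2^{k/2}$ elements of length $k\ge1$, with $c_k=2$ for even $k$ and $c_k=3/\sqrt2$ for odd $k$. By the renewal theorem, $e^{-\alpha n}\E V(n)$ does not converge.

We do not determine whether one can take $\tau=1$ in Corollary \ref{cor.perc}, and we do not prove almost sure convergence.
\end{remark}

\subsection*{A flow space for the random metric}
We construct a random Patterson-Sullivan measure $M^\om$ on limits $u$ of the functions $T(\cdot,a)-t$. A {\it $u$-ray} is an infinite path along which $u$ drops by exactly the weight of each edge. For two such functions put
$$\pr uv=\inf_{x\in\Ga}\,(u(x)+v(x)).$$
The measure $d\m=dM^\om(u)\,dM^\om(v)\,d\PP(\om)$ is invariant under $\Ga$ and under the flow $(\om,u,v)\mapsto(\om,u-t,v+t)$. It plays the role of the Bowen-Margulis-Sullivan measure \cite{Sullivan}. Two facts about it drive the proof.

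\begin{theorem}[Finiteness and coalescence]\label{thm.key}
Under the hypotheses of Theorem \ref{thm.main},
\begin{enumerate}
\item $\m$ induces a finite measure on $\Ga\backslash\{\pr uv<0\}$;
\item for almost every $\om$ and $M^\om$-almost every $u$, any two $u$-rays have infinitely many common vertices.
\end{enumerate}
\end{theorem}

We use hyperbolic geometry only in an auxiliary quasi-tree. There the Poincar\'e series of the elements of bounded displacement converges at the critical exponent. This forces most $T$-geodesics through finite bottlenecks, which gives part (1) and shows that the normalized volume is asymptotically almost periodic. Part (2) then allows us to determine the possible frequencies by a cross-ratio argument in the manner of Babillot \cite{Babillot}.

\section{Preliminaries}

From now on, $\Ga$, $S$ and $\mu$ are as in Theorem \ref{thm.main}. We write $|x|$ for the word length, and $x\simeq y$ if $x$ and $y$ are equal or adjacent. The group acts on configurations by $(g\om)(e)=\om(g^{-1}e)$, and on functions on $\Ga$ in the same way. The letter $C$ denotes constants that may change from line to line and never depend on the variables $t$ and $s$.

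\subsection*{Passage times}
Set
$$P_t(a)=\PP(T(1,a)\le t),\quad Z(t)=\E V(t),\quad G_s(a)=\E e^{-sT(1,a)},\quad \cP(s)=\sum_aG_s(a).$$
Fix $s_0>0$ with $\#S\int e^{-s_0\beta}d\mu(\beta)\le1/4$. Markov's inequality, summed over self-avoiding paths with at least $n$ edges, gives
\begin{equation}\label{eq.count}
\sum_{|a|=n}P_t(a)\le2\cdot4^{-n}e^{s_0t}.
\end{equation}
Hence $Z(t)<\infty$, and we discard the null set on which some $T$-ball is infinite. Then every infinite path has infinite time, and any two points of a cluster are joined by a geodesic. By choosing a predecessor for each vertex, we get a {\it geodesic tree} from any given root.

We use two correlation inequalities. The BK inequality \cite{BK} bounds the probability that there are pairwise edge-disjoint paths from $x_i$ to $y_i$ of times at most $t_i$, $1\le i\le k$, by $\prod_iP_{t_i}(x_i^{-1}y_i)$. The Harris inequality and the triangle inequality give
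\begin{equation}\label{eq.harris}
G_s(gh)\ge G_s(g)G_s(h).
\end{equation}
The indistinguishability theorem of Lyons-Schramm, together with the ergodicity of $\PP$, takes the following form.

\begin{theorem}\cite[Theorem 3.3, Remark 3.4]{LS}\label{thm.LS}
A $\Ga$-invariant measurable function of pairs $(\om,\mathcal C)$, where $\mathcal C$ is an infinite cluster of $\om$, is almost surely constant.
\end{theorem}

\subsection*{The quasi-tree}
By Balasubramanya \cite{Bal}, $\Ga$ has a non-elementary acylindrical action on a graph $X$ that is quasi-isometric to a tree. Fix a vertex $o\in X$ and put $\|g\|=d_X(o,go)$, so that $\|g\|\le C|g|$. Let $(x|y)_z$ be the Gromov product of $xo$ and $yo$ at $zo$, and let $(x|y)=(x|y)_1$. Fix $\delta$ with
$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta\quad\text{for all }x,y,z\in\Ga.$$
For each $a\in\Ga$ choose a geodesic $[o,ao]$, and let $a[k]$ be its point at distance $k$ from $o$. We need two properties.
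\begin{itemize}
\item[(Q)] There is $D$ such that, for every point $\xi$ of a geodesic $[xo,yo]$, every path from $x$ to $y$ in the Cayley graph has a vertex $z$ with $d_X(zo,\xi)\le D$.
\item[(A)] For every $R$ there are $L_R$ and $N_R$ such that, if $d_X(\xi_1,\xi_2)\ge L_R$ and $\xi_1',\xi_2'\in X$, then at most $N_R$ elements $g$ satisfy $d_X(g\xi_i,\xi_i')\le R$ for $i=1,2$.
\end{itemize}
Here (Q) is the bottleneck property of quasi-trees (see \cite[Section 2]{Bal}), and (A) is acylindricity with constant $2R$. The next lemma is a variant of a concatenation argument of Schesler \cite{Schesler}.

\begin{lemma}\label{lem.glue}
There are a finite set $\Sigma\subset\Ga$, a constant $N$, and a choice of $f\in\Sigma$ for each $(y,g,h)\in\Ga^3$, such that $w=gfh$ has the following properties:
\begin{enumerate}
\item $(1|w)_g\le N$ and $(y|w)_g\le N$;
\item for fixed $y$ and $k$, a given $w$ arises from at most $N$ pairs $(g,h)$ with $\|g\|=k$.
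\end{enumerate}
\end{lemma}

\begin{proof}
Take four pairwise independent loxodromic elements $f_i$ \cite[Theorem 1.1]{Osin}. There is $D_1$ such that $(f_i^n|f_j^n)\le D_1-\delta$ for all $i\ne j$ and $n\in\Z$. So, for given $n$, each $x\in\Ga$ has $(x|f_i^n)>D_1$ for at most one $i$. Let $\Sigma=\{f_1^n,\dots,f_4^n\}$ with $n$ large, and choose $f\in\Sigma$ such that $(g^{-1}|f)$, $(g^{-1}y|f)$ and $(h|f^{-1})$ are at most $D_1$.

Both $(f|fh)$ and $(f^{-1}|f^{-1}g^{-1})$ are at least $\|f\|-D_1>D_1+\delta$. By hyperbolicity, $(1|w)_g$, $(y|w)_g$ and $(1|w)_{gf}$ are at most $D_1+\delta$. Thus $go$ and $gfo$ lie within a distance $R$, independent of $n$, of points of $[o,wo]$ that are determined by $\|g\|$ and $\|gf\|$. Take $n$ so large that $\|f\|\ge L_R$. Given $\|g\|$, there are boundedly many choices for $f$ and $\|gf\|$, and by (A) each leaves at most $N_R$ choices for $g$.
\end{proof}

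\section{Purely exponential growth}

In this section we determine the order of growth of $V(t)$, and show that thin parts of the Poincar\'e series converge at the critical exponent.

\begin{theorem}\label{thm.growth}
There is $\alpha>0$ such that for all $t,R\ge0$, $k\ge1$ and $y\in\Ga$:
\begin{enumerate}
\item $C^{-1}e^{\alpha t}\le Z(t)\le Ce^{\alpha t}$;
\item $\E V(t)^k\le C_ke^{k\alpha t}$;
\item $\sum_{g:\,(1|y)_g\le R}G_\alpha(g)\le C(R+1)$.
\end{enumerate}
\end{theorem}

For $y=1$, the sum in (3) is over $\{\|g\|\le R\}$, which may be an infinite set. This estimate takes the place of the critical gap for cusps in \cite{DOP}. For (1) we combine a differential inequality with submultiplicativity, as in \cite{Hutchcroft}. Part (2) is a tree-graph bound \cite{AN}.

Consider a path from $a$ to $b$ of time at most $t+s$. By stopping at the last vertex reached within time $t$, we find on it vertices
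\begin{equation}\label{eq.cut}
x\simeq y\quad\text{with}\quad T(a,x)\le t\quad\text{and}\quad T(y,b)\le s.
\end{equation}
On a geodesic the two pieces are edge-disjoint, so the BK inequality gives
$$Z(t+s)\le C_0Z(t)Z(s),\qquad C_0=1+\#S.$$
By Fekete's lemma, $\alpha=\lim t^{-1}\log Z(t)\ge0$ exists and $Z(t)\ge C_0^{-1}e^{\alpha t}$. The series $\cP(s)=s\int_0^\infty e^{-st}Z(t)\,dt$ converges for $s>\alpha$.

\begin{lemma}\label{lem.series}
For $\alpha<s\le\alpha+1$, $y\in\Ga$ and $R\ge0$,
$$\sum_{g:\,(1|y)_g\le R}G_s(g)\le C(R+1)\quad\text{and}\quad\cP(s)^2\le C(\cP(s)-\cP'(s)).$$
\end{lemma}

\begin{proof}
With $w=gfh$ as in Lemma \ref{lem.glue}, \eqref{eq.harris} gives $G_s(g)G_s(h)\le CG_s(w)$. We have the identity
$$(y|w)=\|g\|-(1|y)_g-(1|w)_g+(y|w)_g.$$
If $(1|y)_g\le R$, it shows that $w$ leaves at most $R+2N+1$ values for $\|g\|$. Sum over these $g$ and all $h$, and divide by $\cP(s)$. This gives the first inequality.

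For arbitrary $g$ we have $\|g\|\le\|w\|+2N$. Hence $\cP(s)^2\le C\sum_w(1+|w|)G_s(w)$. Separate the cases $|w|\le s_0T(1,w)$ and $|w|>s_0T(1,w)$, and apply \eqref{eq.count} to the latter:
$$\sum_w|w|G_s(w)\le-s_0\cP'(s)+2\sum_nn(e/4)^n.$$
Since $\cP\ge1$, the second inequality follows.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.growth}}
Suppose that $\alpha=0$. Letting $s\to0$ in Lemma \ref{lem.series}, we see that the cluster $\mathcal C$ of $1$ satisfies
$$\E\#\{g\in\mathcal C:\|g\|\le R\}\le C(R+1).$$
Let $\kappa=\max_{g\in S}\|g\|$. The disjoint finite sets $\{g\in\mathcal C:j\kappa\le\|g\|<(j+1)\kappa\}$ separate $1$ from infinity in $\mathcal C$. By Fatou's lemma, almost surely infinitely many of them have the same size. So deleting edges independently with any positive probability makes the cluster of $1$ finite. This contradicts $\mu((0,\infty))>p_c$. Thus $\alpha>0$, and (3) follows by letting $s\to\alpha$.

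The lower bound on $Z$ shows that $\cP(s)\to\infty$ as $s\to\alpha$. By Lemma \ref{lem.series}, $(1/\cP)'$ is then bounded below by a positive constant near $\alpha$. Hence $\cP(s)\le C/(s-\alpha)$. Put $z(t)=e^{-\alpha t}Z(t)$. Taking $s=\alpha+1/t$ gives $\int_0^tz\le Ct$ for large $t$, and therefore
$$t\sqrt{z(t)}\le\int_0^t\sqrt{C_0z(r)z(t-r)}\,dr\le\sqrt{C_0}\int_0^tz\le Ct.$$
This proves (1).

Let $a_1,\dots,a_k\in B(t)$. The part of the geodesic tree from $1$ that they span consists of $2k-1$ edge-disjoint paths, possibly trivial, arranged as a binary tree with branch points $z_1,\dots,z_{k-1}$. Give the root height $0$, the point $z_i$ height $j_i=\lfloor T(1,z_i)\rfloor$, and the leaves height $t$. The time of each path exceeds its height difference by at most $1$. These differences add up to $kt-\sum j_i$. By the BK inequality and (1), a given shape and given heights contribute at most $Ce^{\alpha(kt-\sum j_i)}$ to $\E V(t)^k$. Summation gives (2). \qed

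\medskip
We will often use the elementary bound
\begin{equation}\label{eq.sum}
\sum_{j\ge0}e^{-sj}P_{j+1}(z)\le CG_s(z)\quad\text{for }s\in\{\alpha,2\alpha\}.
\end{equation}

\begin{corollary}\label{cor.shadow}
Let $t\ge0$.
\begin{enumerate}
\item If every path from $1$ to $A'\subset\Ga$ meets $A\subset\Ga$, then
$$\sum_{a\in A'}P_t(a)\le Ce^{\alpha t}\sum_{z\in A}G_\alpha(z).$$
\item For $y\in\Ga$ and $K\ge1$, we have $\sum_{a:\,(a|y)\ge K}P_t(a)\le Ce^{\alpha t}/K$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the BK inequality, the left side of (1) is at most $\sum_{z\in A}\sum_jP_{j+1}(z)Z(t-j)$. Now apply \eqref{eq.sum}.

In (2) we may assume $\|y\|\ge K$. If $(a|y)\ge K$, then $a[k]$ is uniformly close to $y[k]$ for all integers $0\le k\le K$. By (Q), every path from $1$ to $a$ meets $A_k=\{z:d_X(zo,y[k])\le R\}$, for a fixed $R$. These sets lie in $\{z:(1|y)_z\le R\}$ and have bounded overlap. By Theorem \ref{thm.growth}(3), the sum of $G_\alpha$ over one of them is at most $C/K$. Apply (1) to that set.
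\end{proof}

\section{Bottlenecks}

Call a pair $(a,b)\in B(t)\times B(s)$ {\it $(t,s,r)$-bad} if \eqref{eq.cut} holds for some $x\simeq y$ with $|x|>r$. If a pair is not bad, then every path from $a$ to $b$ of time at most $t+s$ visits the word ball of radius $r$. We show that bad pairs are rare.

\begin{theorem}\label{thm.lens}
We have
$$\lim_{r\to\infty}\ \sup_{t,s\ge0}\ e^{-\alpha(t+s)}\,\E\#\{(t,s,r)\text{-bad pairs}\}=0.$$
\end{theorem}

We first treat one endpoint at a time.

\begin{lemma}\label{lem.thin}
Fix $K\ge0$. Let $H_r(t)$ be the number of $a\in B(t)$ for which there is $x$ with $|x|>r$, $T(x,a)\le t$ and $\|x\|\le K$. Then
$$\lim_{r\to\infty}\sup_{t\ge0}e^{-\alpha t}\E H_r(t)=0.$$
\end{lemma}

\begin{proof}
By hyperbolicity there is $R_0\ge K$, independent of $L$, such that $x^{-1}\cdot a[L]$ is within $R_0$ of $(x^{-1}a)[L]$ whenever $\|x\|\le K$ and $\|a\|\ge L+K$. Put $R=R_0+2D$ and $L=L_R+D$. Call $g$ a {\it gate} of $a$ if $d_X(go,a[L])\le D$. Let $\Ga_r$ be the set of $a$ with $\|a\|\ge L+K$ that have a gate of word length at most $r$.

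If $a\notin\Ga_r$ and $|a|>r$, then by (Q) every path from $1$ to $a$ has a vertex $z$ with $|z|>r$ and $\|z\|\le L+K+D$. Corollary \ref{cor.shadow}(1) and Theorem \ref{thm.growth}(3) give
$$\e(r):=\limsup_{t\to\infty}e^{-\alpha t}\sum_{a\notin\Ga_r}P_t(a)\longrightarrow0\quad\text{as }r\to\infty.$$

Let $a\in\Ga_{r_1}$ have a gate $g$ with $|g|\le r_1$. Let $\|x\|\le K$ and $a'=x^{-1}a$. Then $x^{-1}$ moves $o$ to within $K$ of $o$, and it moves $go$ to within $R_0+D$ of $a'[L]$. Since $\|g\|\ge L_R$, property (A) has two consequences.
\begin{itemize}
\item A given $a'$ arises from at most $N_R\#\{|g|\le r_1\}$ such pairs $(a,x)$.
\item If $a'\in\Ga_{r_2}$, then $x$ lies in a finite set depending only on $r_1$ and $r_2$. Indeed, $a'[L]$ is then within $D$ of one of finitely many points.
\end{itemize}
As $\PP(T(x,a)\le t)=P_t(a')$, it follows that for $r$ large in terms of $r_1$ and $r_2$,
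$$\limsup_{t\to\infty}e^{-\alpha t}\E H_r(t)\le\e(r_1)+N_R\#\{|g|\le r_1\}\,\e(r_2).$$
The right side is small if we choose first $r_1$ and then $r_2$ large. Finally, $H_r(t)$ decreases in $r$ and increases in $t$, and $\E H_r(t_0)\to0$ for each fixed $t_0$ by dominated convergence. This gives uniformity in $t$.
\end{proof}

\begin{lemma}\label{lem.horo}
Lemma \ref{lem.thin} remains true when the condition $\|x\|\le K$ is replaced by $(x|a)\le K$.
\end{lemma}

\begin{proof}
If $(x|a)\le K$, then by (Q) a $T$-geodesic from $x$ to $a$ has a vertex $z$ with $\|z\|\le K'$, where $K'$ depends only on $K$. We have $T(x,z)+T(z,a)\le t$. Fix $r_1$ and $c$, and distinguish three cases.

The points $a$ for which $|z|>r_1$ are controlled by Lemma \ref{lem.thin}. The expected number of those for which $|z|\le r_1$ and $T(z,a)\le t-c$ is at most $\#\{|z|\le r_1\}Z(t-c)$. In the remaining case, $T(x,z)\le c$ for some $|z|\le r_1$ and $|x|>r$. The probability $\eta_r$ of this event tends to $0$ as $r\to\infty$, and its contribution is at most $\eta_r^{1/2}\|V(t)\|_2$. Choose $r_1$, $c$ and $r$ large, in this order.
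\end{proof}

\subsection*{Proof of Theorem \ref{thm.lens}}
Consider first all pairs in $B(t)\times B(s)$ with $(a|b)>K$. Let $z$ be their branch point in the geodesic tree from $1$. Then $(z^{-1}a|z^{-1}b)>K-\|z\|$. By the BK inequality, Corollary \ref{cor.shadow}(2) and \eqref{eq.sum}, the expected number of these pairs is at most
\begin{multline*}
\sum_z\sum_{j\ge0}P_{j+1}(z)\sum_{(a'|b')>K-\|z\|}P_{t-j}(a')P_{s-j}(b')\\
\le Ce^{\alpha(t+s)}\sum_z\frac{G_{2\alpha}(z)}{\max(1,K-\|z\|)}.
\end{multline*}
The last sum tends to $0$ as $K\to\infty$, because $\cP(2\alpha)<\infty$.

Now fix $K$ and let $(a,b)$ be a bad pair with $(a|b)\le K$. By hyperbolicity, $(x|a)$ or $(y|b)$ is at most $K+C$. So the number of these pairs is at most $H_r(t)V(s)+V(t)H_{r-1}(s)$, with $H_r$ as in Lemma \ref{lem.horo}. We have
$$\E H_r(t)^2\le(\E H_r(t))^{1/2}(\E V(t)^3)^{1/2}.$$
The Cauchy-Schwarz inequality and Theorem \ref{thm.growth}(2) finish the proof. \qed

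\section{Almost periodicity}

For a bounded measurable function $\psi$ of $\om$ and a compactly supported Lipschitz function $h$ on $\R$, define
$$A_{\psi,h}(t)=e^{-\alpha t}\,\E\Big[\psi(\om)\sum_bh(T(1,b)-t)\Big].$$
Here and below, compactly supported functions vanish at $\infty$.

\begin{theorem}\label{thm.ap}
On $[0,\infty)$, the function $A_{\psi,h}$ is the sum of a Bohr almost periodic function and a function tending to $0$.
\end{theorem}

By a theorem of Fr\'echet (see \cite[Section 4.7]{ABHN}), a bounded continuous function on $[0,\infty)$ has this form if its translates by $s\ge0$ are totally bounded in the supremum norm. We verify this condition.

Let $\cH_\om$ be the set of functions $u:\Ga\to(-\infty,\infty]$ that are finite exactly on one cluster and satisfy $u(x)\le u(y)+T(x,y)$. With pointwise convergence, it is a locally compact space in which the sets $\{|u(x)|\le c\}$ are compact. It carries the measures
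$$M_t^\om=e^{-\alpha t}\sum_{a\in\Ga}\delta_{T(\cdot,a)-t}.$$
A {\it test function} is a bounded Lipschitz function of $(u(w)\wedge c)_{w\in Q}$ that vanishes unless $|u(w_0)|<c$. Here $Q\subset\Ga$ is finite, $w_0\in Q$, and $c>0$. By the Stone-Weierstrass theorem, a fixed countable family of test functions determines vague convergence on every $\cH_\om$.

\begin{lemma}\label{lem.compact}
For each test function $\varphi$, the set $\{M_t(\varphi):t\ge0\}$ is relatively compact in $L^2(\PP)$.
\end{lemma}

\begin{proof}
Let $Y=M_t(\varphi)$. Let $E_r$ be the set of edges inside the word ball of radius $r$, which we take to contain $Q$. Let $\mathcal F_r$ be generated by their weights. Write $\om^e$ for $\om$ with the weight of $e$ resampled. The Efron-Stein inequality gives
$$\|Y-\E(Y|\mathcal F_r)\|_2^2\le\sum_{e\notin E_r}\E\big[|Y(\om)-Y(\om^e)|^2\one_{\om(e)<\om^e(e)}\big].$$
Raising $\om(e)$ affects the term of $a$ only if, for some $w\in Q$, we have $T(w,a)\le t+c$ and $e$ lies on the path to $a$ in the geodesic tree from $w$. Two such points $a,b$ for the same $w$ give four edge-disjoint paths: from $w$ to an endpoint $x$ of $e$, from $x$ to a branch point, and from there to $a$ and to $b$. By the BK inequality and \eqref{eq.sum}, the expected number of such pairs for a given $x$ is at most
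$$\sum_{0\le i\le j}P_{i+1}(w^{-1}x)Z(j-i+1)Z(t+c-j)^2\le Ce^{2\alpha t}G_{2\alpha}(w^{-1}x).$$
Since $\cP(2\alpha)<\infty$, we get $\|Y-\E(Y|\mathcal F_r)\|_2\to0$ as $r\to\infty$, uniformly in $t$.

Whatever the weights on $E_r$ are, each $a$ that contributes to $Y$ is reached within time $t+c$ from the word ball of radius $r$ by a path avoiding $E_r$. The expected number of such $a$ is at most $C_re^{\alpha t}$. Hence $\E(Y|\mathcal F_r)$ is bounded uniformly in $t$. It is also uniformly Lipschitz in the finite weights, once the set of infinite edges of $E_r$ is fixed. The Arzel\`a-Ascoli theorem and dominated convergence show that these functions are relatively compact in $L^2$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.ap}}
Write $A=A_{\psi,h}$, let $h$ be supported in $[-c,c]$, and fix $\e>0$. For $K\ge2c$, let $\chi:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-K,K]$, and zero outside $[-K-1,K+1]$. Given $t,s\ge0$ and $a,b\in\Ga$, put
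$$u=T(\cdot,a)-t,\qquad v=T(\cdot,b)-s,\qquad n(a,b)=\sum_x\chi(u(x))\chi(v(x)).$$

Suppose that $|T(1,b)-t-s|\le c$ and $n(1,b)<1$. Then a geodesic from $1$ to $b$ has no vertex $x$ with $|T(1,x)-t|\le K-c$. So it has an edge $xy$ with $T(1,x)\le t-K+c$ and $T(y,b)\le s-K+2c$. By the BK inequality, the expected number of such $b$ is at most $Ce^{\alpha(t+s-2K)}$. For large $K$, we therefore change $A(t+s)$ by at most $\e$ if we multiply the term of $b$ by $n(1,b)/\max(1,n(1,b))$. Expand the numerator as a sum over $x$, and translate $x$ to $1$. This gives
\begin{equation}\label{eq.split}
e^{-\alpha(t+s)}\,\E\sum_{a,b}\psi(a^{-1}\om)\,\chi(u(1))\chi(v(1))\,\frac{h(T(a,b)-t-s)}{\max(1,n(a,b))}.
\end{equation}

If a contributing pair is not $(t+K+1,s+K+1,r)$-bad, then by \eqref{eq.cut} the fraction in \eqref{eq.split} equals
$$\Phi(u,v)=\frac{h\big(\min_{|x|\le r}(u(x)+v(x))\big)}{\max\big(1,\sum_{|x|\le r}\chi(u(x))\chi(v(x))\big)}.$$
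By Theorem \ref{thm.lens}, for large $r$ we may use $\Phi$ for all pairs, at a cost of $\e$. The pairs with $\min_{|x|\le r}(u\wedge v)(x)<-k$ contribute at most $C_{K,r}e^{-\alpha k}$, by Theorem \ref{thm.growth}(2). So for large $k$ we may also replace $\Phi(u,v)$ by $\Phi(u\vee(-k),v\vee(-k))$, at a cost of $\e$.

The last function is continuous on a finite product of copies of $[-\infty,\infty]$. It is therefore a uniform limit of finite sums of products of a function of $u$ and a function of $v$, each Lipschitz in truncated coordinates. We obtain finitely many test functions $\varphi_i$ such that
$$\Big|A(t+s)-\sum_i\E\big[U_{i,t}\,M_s(\varphi_i)\big]\Big|\le4\e\quad\text{for all }t,s\ge0.$$
Here the random variables $U_{i,t}$ do not depend on $s$, and $|U_{i,t}|\le Ce^{-\alpha t}V(t+K+1)$. They are thus bounded in $L^2$. By Lemma \ref{lem.compact}, the translates $A(\cdot+s)$ are covered by finitely many balls of radius $5\e$. \qed

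\section{Finiteness of the Bowen-Margulis-Sullivan measure}

\subsection*{Patterson-Sullivan measures}
We pass to a limit by averaging in time, as is done for Busemann functions in \cite{DH}. By Lemma \ref{lem.compact}, the time averages of $e^{-i\theta t}M_t(\varphi)$ stay in a compact subset of $L^2$. A diagonal argument gives $t_k\to\infty$ such that the vague limit
$$M^\om=\lim_{k\to\infty}\frac1{t_k}\int_0^{t_k}M_t^\om\,dt$$
exists almost surely. We fix $M^\om$ once and for all. For each $\theta\in\R$, a further subsequence gives a limit $M_\theta^\om$ of the averages of $e^{-i\theta t}M_t^\om$. On test functions, both limits also hold in $L^2$. Both families are $\Ga$-equivariant, and
$$dM_\theta^\om(u)=F_\theta(\om,u)\,dM^\om(u)$$
for a $\Ga$-invariant measurable function with $|F_\theta|\le1$.

The map $u\mapsto u+c$ sends $M_t^\om$ to $e^{-\alpha c}M_{t-c}^\om$. So it sends $M^\om$ to $e^{-\alpha c}M^\om$, and we may choose $F_\theta$ such that
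\begin{equation}\label{eq.eigen}
F_\theta(\om,u+c)=e^{i\theta c}F_\theta(\om,u).
\end{equation}
For each $x$, the equation $u(x)=\min_{xy\in E}(\om(xy)+u(y))$ fails on an open set of $M_t^\om$-measure at most $e^{-\alpha t}$. It therefore holds for $M^\om$-almost every $u$. For such $u$, a $u$-ray starts at each point where $u$ is finite, and $u\to-\infty$ along it.

\subsection*{The flow space}
Let $\cX$ be the set of triples $(\om,u,v)$ such that $u,v\in\cH_\om$ are finite on the same cluster. The measure $d\m=dM^\om(u)\,dM^\om(v)\,d\PP(\om)$ on $\cX$ is invariant under $\Ga$ and under the flow $\phi_t(\om,u,v)=(\om,u-t,v+t)$. Put
$$L_t=\{x\in\Ga:u(x)\le t\text{ and }v(y)\le-t\text{ for some }y\simeq x\},$$
so that $L_t=L_0\circ\phi_t$.

\begin{theorem}[Theorem \ref{thm.key}(1)]\label{thm.finite}
For almost every triple in $\cX$, the sets
\begin{equation}\label{eq.finite}
\{(x,y):x\simeq y,\ u(x)<K,\ v(y)<K\},\qquad K>0,
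\end{equation}
are finite, and the infimum $\pr uv$ is attained. Moreover $\m(1\in L_0)<\infty$, and
$$\bar\m(\mathcal A)=\int_{\mathcal A}\frac{\one_{1\in L_0}}{\#L_0}\,d\m$$
is a finite $\{\phi_t\}$-invariant measure on the $\Ga$-invariant subsets of $\{\pr uv<0\}$. Among these sets, $\bar\m$ and $\m$ have the same null sets.
\end{theorem}

\begin{proof}
Let $U_r$ be the set of pairs $(u,v)$ such that $u(1),v(1)<K$ and \eqref{eq.finite} contains a pair with $|x|>r$. By Theorem \ref{thm.lens}, $\E(M_t\otimes M_s)(U_r)\to0$ as $r\to\infty$, uniformly in $t$ and $s$. Since $U_r$ is open, Fatou's lemma gives $\m(U_r)\to0$. By $\Ga$-invariance, the sets \eqref{eq.finite} are finite almost everywhere.

The function $u+v$ does not increase along a $u$-ray or a $v$-ray. Start at a point where $u+v<2K$. If $v\ge K$ there, follow a $v$-ray until $v$ drops below $K$. If $u\ge K$, follow a $u$-ray in the same way. In all cases we reach a pair in \eqref{eq.finite}. Hence $\pr uv$ is a minimum over a finite set. The same argument shows that $L_t\ne\emptyset$ when $\pr uv<0$.

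By Theorem \ref{thm.growth}(2), $M^\om(u(1)\le0)$ is square integrable. So $\m(1\in L_0)<\infty$. For a $\Ga$-invariant set $\mathcal A$, translating $x$ to $1$ gives
$$\bar\m(\mathcal A)=\sum_x\int_{\mathcal A}\frac{\one_{1\in L_0}\one_{x\in L_t}}{\#L_0\,\#L_t}\,d\m=\int_{\mathcal A}\frac{\one_{1\in L_t}}{\#L_t}\,d\m=\bar\m(\phi_t\mathcal A).$$
The assertion on null sets holds because $L_0$ is finite and non-empty.
\end{proof}

Any triple can be moved into $\{\pr uv<0\}$ by subtracting an integer from $v$. Poincar\'e recurrence therefore gives the following.

\begin{corollary}\label{cor.rec}
Let $\mathcal A\subset\cX$ be measurable, and invariant under $\Ga$ and under adding constants to $v$. For almost every $(\om,u,v)\in\mathcal A$, there are arbitrarily negative integers $c$ with $(\om,u-c,v)\in\mathcal A$.
\end{corollary}

\subsection*{Finite modifications}

\begin{lemma}\label{lem.modify}
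Suppose that the limits above exist for $\om$ and $\om'$, and that these configurations differ on a finite set $J$ of edges. There is a measure isomorphism $u\mapsto u'$ from $(\cH_\om,M^\om)$ to $(\cH_{\om'},M^{\om'})$ that carries $M_\theta^\om$ to $M_\theta^{\om'}$. It satisfies $u\wedge c=u'\wedge c$ for all sufficiently negative $c$.
\end{lemma}

\begin{proof}
Suppose first that $\om'\le\om$, and let $T'$ be the passage time for $\om'$. Let $\partial J$ be the set of endpoints of $J$, and put
$$u'(x)=\min_{y\in\partial J\cup\{x\}}\big(T'(x,y)+u(y)\big).$$
This is a continuous proper map $\cH_\om\to\cH_{\om'}$ that sends $T(\cdot,a)-t$ to $T'(\cdot,a)-t$. So the limits for $\om'$ exist as soon as those for $\om$ do, and are their images. We have $u\wedge c=u'\wedge c$ for $c\le\min_{\partial J}u$. By the existence of rays, almost every $u$ satisfies
$$u(x)=\inf\{T(x,y)+u(y):u(y)<c\}\quad\text{for all }x\text{ and }c.$$
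Hence the map is injective on a conull set. In general, compare both $\om$ and $\om'$ with $\om\wedge\om'$.
\end{proof}

Resampling the weights on $J$ preserves $\PP$. So Fubini's theorem gives the following principle.
\begin{itemize}
\item[(M)] Fix $\theta$ and a null subset of $\cX$. For almost every triple, every finite $J\subset E$, and $\mu^J$-almost every choice of new weights on $J$, the modified triple $(\om',u',v')$ avoids the null set, and
$$F_\theta(\om',u')=F_\theta(\om,u),\qquad F_\theta(\om',v')=F_\theta(\om,v).$$
\end{itemize}

\section{Coalescence of geodesic rays}

An infinite path $(x_n)_{n\ge0}$ is {\it $u$-asymptotic} if $\om(x_0\cdots x_n)+u(x_n)$ is bounded above. Every $u$-ray has this property. We prove a stronger form of Theorem \ref{thm.key}(2).

\begin{theorem}\label{thm.coal}
For almost every $(\om,u)$, any two $u$-asymptotic paths have infinitely many common vertices.
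\end{theorem}

Like the planar coalescence theorem of Licea-Newman \cite{LN}, this is proved by a local modification. We create one place where all nearly geodesic lines must meet, and then apply recurrence.

\subsection*{Lines}
Fix a triple for which $u$ and $v$ have rays and the first assertion of Theorem \ref{thm.finite} holds. The {\it excess} of a finite path $\pi$ from $x$ to $y$ is
$$\exc(\pi)=v(x)+\om(\pi)+u(y)-\pr uv\ge0.$$
It does not decrease when $\pi$ is extended. The excess of an infinite or bi-infinite path is the supremum over its finite subpaths. A {\it $K$-line} is a bi-infinite path of excess at most $K$.

Along a $K$-line, $u$ goes from $+\infty$ to $-\infty$, and $v$ does the opposite. Erasing loops turns it into a self-avoiding $K$-line. A reversed $v$-ray and a $u$-ray from a minimizer of $u+v$ form a $0$-line, and $u$ is strictly decreasing along every $0$-line. Every $K$-line contains an edge of
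$$J(c,K)=\{xy\in E:u(y)\le c<u(x),\ \exc(xy)\le K\}.$$
This set is finite by Theorem \ref{thm.finite}, since its edges satisfy $v(x)\le\pr uv+K-c$.

Let $(\om',u',v')$ be a finite modification, and put $\Delta=\pr uv-\pr{u'}{v'}$. Let $\pi$ be a line for one of the two triples, with finite weights in both. Then $u=u'$ far forward on $\pi$, and $v=v'$ far backward. Hence
\begin{equation}\label{eq.exc}
\exc'(\pi)=\exc(\pi)+\sum_{e\in\pi}(\om'(e)-\om(e))+\Delta.
\end{equation}

\begin{lemma}\label{lem.pinch}
For almost every triple there is an integer $K_0$ with the following property. For every integer $K'\ge0$ there are a $K_0$-line $\pi_0$, a finite set $J\subset E$, and a set of new weights on $J$ of positive $\mu^J$-measure, such that in the modified triple:
\begin{enumerate}
\item $\pi_0$ is still a $K_0$-line;
\item any two $K'$-lines meet within a fixed finite set of vertices.
\end{enumerate}
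\end{lemma}

\begin{proof}
Since $\mu$ is not a point mass, there are $b,\eta>0$ such that $(0,b-\eta]$ and $[b+\eta,\infty]$ both have positive measure. Call an edge {\it heavy} if its weight is at least $b$. By (M), we may assume that the modified triples below have $0$-lines. It suffices to prove (2) for self-avoiding lines.

\medskip
\noindent{\bf Case 1.} Suppose that for some $K_0$, self-avoiding $K_0$-lines can contain arbitrarily many heavy edges. Take such a line $\pi_0$ with heavy edges $e_1,\dots,e_n$, where $n>2(K'+K_0)/\eta$. Give these edges new weights in $(0,b-\eta]$. This lowers $e_i$ by some $\eta_i\ge\eta$.

Applying \eqref{eq.exc} to $\pi_0$ and to a new $0$-line gives
$$\sum\eta_i-K_0\le\Delta\le\sum\eta_i.$$
The upper bound proves (1). The lower bound gives $\exc'(\pi)\ge\sum_{e_i\notin\pi}\eta_i-K_0$ for every self-avoiding line $\pi$. So each new $K'$-line contains more than half of the $e_i$, which proves (2).

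\medskip
\noindent{\bf Case 2.} Otherwise, put $K_0=0$ and let $\pi_0$ be a $0$-line. Let $n_0$ bound the number of heavy edges on self-avoiding $K'$-lines. Choose levels $c_1,\dots,c_n$, with $n>2(n_0+K'/\eta)$, such that the finite sets $J(c_i,K')$ are disjoint. Each contains exactly one edge $e_i$ of $\pi_0$. Give all the other non-heavy edges of these sets new weights in $[b+\eta,\infty]$.

Applying \eqref{eq.exc} to $\pi_0$ and to a new $0$-line gives $\Delta=0$, and hence (1). A new self-avoiding $K'$-line is then an old $K'$-line. It uses at most $K'/\eta$ modified edges and at most $n_0$ edges that were heavy. It meets every $J(c_i,K')$, so it contains more than half of the $e_i$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.coal}}
We apply Corollary \ref{cor.rec} to two families of events, indexed by integers $K$ and $\ell$:
\begin{itemize}
\item the endpoints of $J(0,K)$ form a set of $T$-diameter at most $\ell$;
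\item any two $K$-lines have a common vertex with $|u|\le\ell$.
\end{itemize}
The latter events are coanalytic, hence measurable. Take a triple outside the resulting null set, for which Lemma \ref{lem.pinch} holds and for which (M) holds with respect to that null set.

Let $\pi_1,\pi_2$ be $u$-asymptotic paths. They have excess at most $K$ for some integer $K\ge K_0$. By recurrence there is $\ell$ such that the endpoints of $J(c,K)$ have $T$-diameter at most $\ell$ for arbitrarily negative $c$. Apply Lemma \ref{lem.pinch} with $K'=K_0+K+2\ell$, and choose the modified triple outside the null set. By recurrence for that triple, any two of its $K'$-lines have common vertices at which $u'$ is arbitrarily negative.

Take a very negative $c$ as above. Both $\pi_0$ and $\pi_i$ contain an edge of $J(c,K)$. Let $y_0$ and $y_i$ be the endpoints of these edges at which $u\le c$. Follow $\pi_0$ up to $y_0$, then a $T$-geodesic to $y_i$, and then the rest of $\pi_i$. If $c$ is negative enough, the last two pieces avoid the modified edges, and $u=u'$ on them. The first piece has new excess at most $K_0$. The second adds at most $2\ell$, and the third adds at most $K$.

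We have thus built a new $K'$-line for each $i=1,2$. These two lines meet at vertices where $u'$ is arbitrarily negative. Such vertices lie on the tails of $\pi_1$ and $\pi_2$. \qed

\begin{corollary}\label{cor.buse}
For almost every $(\om,u)$ with $u(1)<\infty$, every $w\in\Ga$ and every $K\ge0$, the identity
\begin{equation}\label{eq.buse}
u(w)-u(1)=T(w,y)-T(1,y)
\end{equation}
holds for all but finitely many $y$ with $T(1,y)+u(y)\le u(1)+K$.
\end{corollary}

\begin{proof}
We may assume that $w$ lies in the cluster of $1$, since otherwise both sides are infinite. Write $d(y)$ for the right side, and let $\pi$ be a $u$-ray from $1$. A $u$-ray from $w$ meets $\pi$. Hence $d(z)=u(w)-u(1)$ for all $z$ far enough along $\pi$.

Suppose that there are infinitely many exceptions $y_n$. After passing to a subsequence, geodesics from $1$ to $y_n$ and from $w$ to $y_n$ converge to $u$-asymptotic paths. These paths contain vertices $z$ and $z'$, respectively, that lie as far along $\pi$ as we wish. For large $n$, the triangle inequality gives $d(z')\le d(y_n)\le d(z)$, a contradiction.
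\end{proof}

\section{Frequencies and volume asymptotics}

Call $\theta\in\R$ a {\it frequency} if $e^{-i\theta t}A_{\psi,h}(t)$ has non-zero mean value on $[0,\infty)$ for some $\psi$ and $h$. This mean value equals $\E[\psi\int h(u(1))\,dM_\theta(u)]$. So for a frequency $\theta$, the function $F_\theta$ is non-zero on a set of positive measure. The remaining step is the following.

\begin{theorem}\label{thm.freq}
If $\mu$ is non-arithmetic, then $0$ is the only frequency. If $\mu$ is arithmetic, then all frequencies lie in $\frac{2\pi}{\tau}\Z$ for some positive $\tau\in\La$.
\end{theorem}

We begin with a version of the Hopf argument.

\begin{proposition}\label{prop.hopf}
For each frequency $\theta$ there is a constant $c_\theta\ne0$ such that
$$F_\theta(\om,u)F_\theta(\om,v)=c_\theta\,e^{i\theta\pr uv}\quad\text{almost everywhere on }\cX.$$
\end{proposition}

\begin{proof}
We first show that $F_\theta(\om,u)e^{-i\theta\pr uv}$ depends only on $(\om,v)$. By \eqref{eq.eigen} and $\Ga$-invariance, it suffices to work on the set $\cX_0=\{u(1)\le0,\ v(1)\le0\}$. On this set $1\in L_0$, so its measure is finite. Fix $\e>0$. Choose $n$ and $K$ such that, outside a subset of $\cX_0$ of measure $\e$,
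$$\#L_0\le n\quad\text{and}\quad u(1)+v(1)-\pr uv\le K.$$

By \eqref{eq.eigen}, $F_\theta e^{-i\theta u(1)}$ is a function of $\om$ and $u-u(1)$. By martingale convergence and Corollary \ref{cor.buse}, we can choose a finite set $Q\subset\Ga$, a measurable function $\Phi$, a number $\ell$, and a set $\mathcal B$ of pairs $(\om,u)$ with the following properties.
\begin{itemize}
\item The set $\mathcal B$ is invariant under adding constants to $u$, and $\m(1\in L_0,\ (\om,u)\in\mathcal B)\le\e/n$.
\item If $(\om,u)\notin\mathcal B$ and $u(1)<\infty$, then
$$\big|F_\theta(\om,u)e^{-i\theta u(1)}-\Phi\big(\om,(u(w)-u(1))_{w\in Q}\big)\big|\le\e.$$
\item For these pairs, \eqref{eq.buse} holds whenever $w\in Q$, $|y|>\ell$ and $T(1,y)+u(y)\le u(1)+K$.
\end{itemize}
Translating $x$ to $1$ and using the flow invariance of $\m$, we get for every $t$ that
\begin{multline}\label{eq.transport}
\m\big(1\in L_0,\ \#L_0\le n,\ x^{-1}(\om,u)\in\mathcal B\text{ for some }x\in L_t\big)\\
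\le n\,\m\big(1\in L_t,\ (\om,u)\in\mathcal B\big)\le\e.
\end{multline}

Choose a $v$-ray from $1$, measurably in $(\om,v)$. For large $t$, let $x=x_t$ be its last vertex with $v(x)>-t$. Since $u+v\le0$ along the ray, we have $x\in L_t$. Also
$$T(x,1)+u(1)-u(x)=u(1)+v(1)-u(x)-v(x)\le K.$$
Let $z$ minimize $u+v$. Corollary \ref{cor.buse}, applied to $v$, gives $T(z,x)=v(z)-v(x)$ for large $t$. Hence $u(x)+v(x)=\pr uv$ for large $t$, and also $|x|>\ell$.

Now apply the last two properties of $\mathcal B$ to $x^{-1}(\om,u)$, with $y=x^{-1}$. By \eqref{eq.transport}, for large $t$ and outside a subset of $\cX_0$ of measure $3\e$,
$$\Big|F_\theta(\om,u)e^{-i\theta\pr uv}-e^{-i\theta v(x)}\Phi\big(x^{-1}\om,(T(xw,1)-T(x,1))_{w\in Q}\big)\Big|\le\e.$$
The second term depends only on $(\om,v)$. Letting $\e\to0$ proves the first claim.

Consequently, $F_\theta(\om,u)F_\theta(\om,v)e^{-i\theta\pr uv}$ depends only on $(\om,v)$. By symmetry it depends only on $\om$ and the common cluster, which is infinite. By Theorem \ref{thm.LS} it is constant. The constant is non-zero because $F_\theta\ne0$ on a set of positive measure.
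\end{proof}

\begin{lemma}\label{lem.lattice}
If $\theta\ne0$ is a frequency, then the finite points of $\operatorname{supp}\mu$ lie in a single coset of $\frac{2\pi}{\theta}\Z$.
\end{lemma}

\begin{proof}
Let $b\le K<\infty$ satisfy $\mu([b,K])>0$. Take a typical triple, and give each edge of $J(0,K)$ of weight less than $b$ a new weight in $[b,K]$. An old $0$-line has only one edge in $J(0,K)$, so \eqref{eq.exc} gives $\Delta\ge-K$. By \eqref{eq.exc} again, a new $0$-line is an old $K$-line, and so it contains an edge $e$ of $J(0,K)$. By (M), we have found a typical triple with a $0$-line through an edge $e$ of finite weight $\beta_0\ge b$.

Now lower the weight of $e$ to $\beta\le b$. Applying \eqref{eq.exc} to $0$-lines before and after this change shows that $\pr uv$ drops by exactly $\beta_0-\beta$. By (M) and Proposition \ref{prop.hopf}, $e^{i\theta\beta}=e^{i\theta\beta_0}$ for $\mu$-almost every $\beta\le b$. As $b$ varies, the intervals $(0,b]$ cover $\mu$-almost all of $(0,\infty)$. Thus $e^{i\theta\beta}$ is $\mu$-almost everywhere constant on $(0,\infty)$.
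\end{proof}

For four functions that are finite on the same cluster, define the {\it cross-ratio}
$$[u_1,u_2;v_1,v_2]=\pr{u_1}{v_1}+\pr{u_2}{v_2}-\pr{u_1}{v_2}-\pr{u_2}{v_1}.$$
We consider it under the measure $(M^\om)^{\otimes4}\,d\PP(\om)$, which does not depend on $\theta$. By Proposition \ref{prop.hopf}, every frequency satisfies
\begin{equation}\label{eq.cross}
\theta\,[u_1,u_2;v_1,v_2]\in2\pi\Z\quad\text{almost everywhere}.
\end{equation}
By Corollary \ref{cor.buse}, differences of finite values of $u$ lie in $\La$. Since $\pr uv$ is attained, the numbers $\pr uv-u(x)-v(x)$ and the cross-ratios also lie in $\La$.

\begin{lemma}\label{lem.cross}
Suppose that $\La$ is countable. Let $\lambda:\La\to\R$ be a homomorphism with $\lambda\ge1$ on the finite points of $\operatorname{supp}\mu$. Then $\lambda([u_1,u_2;v_1,v_2])\ne0$ on a set of positive measure.
\end{lemma}

\begin{proof}
Suppose not. A symmetric kernel whose cross-ratios vanish has the form $k(u)+k(v)$, with $k$ unique up to null sets. So for $x$ in the common cluster,
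$$\lambda\big(\pr uv-u(x)-v(x)\big)=k_x(\om,u)+k_x(\om,v).$$
By uniqueness, the family $(k_x)$ is $\Ga$-equivariant and is unchanged when a constant is added to $u$. Moreover
$$k_y(\om,u)-k_x(\om,u)=\lambda(u(x)-u(y)).$$
So $k_x(\om,u)$ grows by at least $1$ at each step of a $0$-line. Its maximum over the endpoints of the finite set $J(c,0)$ therefore tends to $\infty$ as $c\to-\infty$. This contradicts Corollary \ref{cor.rec}, applied to the events that this maximum is at most $n$ at $c=0$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.freq}}
Suppose that $\La=\beta\Z$ with $\beta>0$, and apply Lemma \ref{lem.cross} with $\lambda(x)=x/\beta$. The cross-ratio takes some value $\pm\tau\ne0$ in $\La$ on a set of positive measure. By \eqref{eq.cross}, every frequency satisfies $\theta\tau\in2\pi\Z$.

Suppose that $\mu$ is non-arithmetic and that $\theta\ne0$ is a frequency. By Lemma \ref{lem.lattice}, the finite support lies in $\beta+\frac{2\pi}{\theta}\Z$ for some $\beta$. Since $\La$ is not cyclic, $\beta$ and $2\pi/\theta$ are rationally independent. So $\lambda(j\beta+2\pi k/\theta)=j$ defines a homomorphism on $\La$. It equals $1$ on the finite support, and it vanishes on almost all cross-ratios by \eqref{eq.cross}. This contradicts Lemma \ref{lem.cross}. \qed

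\subsection*{Proof of Theorem \ref{thm.main}}
Put $Y_h(t)=e^{-\alpha t}\sum_bh(T(1,b)-t)$, so that $A_{\psi,h}(t)=\E[\psi Y_h(t)]$. An almost periodic function is determined by its Fourier-Bohr coefficients.

Suppose that $\mu$ is non-arithmetic. By Theorems \ref{thm.ap} and \ref{thm.freq}, $A_{\psi,h}(t)$ converges for every bounded $\psi$. By Lemma \ref{lem.compact}, $Y_h(t)$ then converges in $L^2$. Its limit equals the limit of its averages, which is $\int h(u(1))\,dM^\om(u)$. By the scaling of $M^\om$, this is
$$W\int_\R h(c)\,\alpha e^{\alpha c}\,dc,\qquad\text{where }W=M^\om(u(1)\le0).$$
Approximate $\one_{(-c,0]}$ from above and below by such functions $h$, and use
\begin{equation}\label{eq.tail}
\|e^{-\alpha t}V(t-c)\|_2\le Ce^{-\alpha c}.
\end{equation}
This gives $e^{-\alpha t}V(t)\to W$ in $L^2$.

Suppose that $\mu$ is arithmetic. The almost periodic part of $A_{\psi,h}$ is then $\tau$-periodic. As before, $Y_h(t+n\tau)$ converges in $L^2$ as $n\to\infty$. All finite values of $T(1,b)-t-n\tau$ lie in the discrete set $\La-t$. Choose $h$ to agree with $\one_{(-c,0]}$ on this set. Then \eqref{eq.tail} gives the $L^2$ convergence in (2). In both cases, Theorem \ref{thm.growth}(2) upgrades the convergence to every $L^q$ with $q<\infty$.

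Let $W_*$ be one of the limits. By Theorem \ref{thm.growth}(1), $\E W_*>0$. Clearly $W_*=0$ when the cluster of $1$ is finite. If $T(x,y)\le c$, then the ball of radius $t$ about $x$ contains the ball of radius $t-c$ about $y$, and in case (2) we may take $c\in\tau\Z$. Hence the property $W_*(x^{-1}\om)>0$ depends only on the cluster of $x$. By Theorem \ref{thm.LS}, it holds almost surely for every infinite cluster. \qed

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. {\it J. Statist. Phys.} 36 (1984).

\bibitem{ABHN} W. Arendt, C. Batty, M. Hieber and F. Neubrander. {\it Vector-valued Laplace transforms and Cauchy problems}. Second edition, Birkh\"auser, 2011.

\bibitem{Babillot} M. Babillot. On the mixing property for hyperbolic systems. {\it Israel J. Math.} 129 (2002).

\bibitem{Bal} S. Balasubramanya. Acylindrical group actions on quasi-trees. {\it Algebr. Geom. Topol.} 17 (2017). arXiv:1602.03941.

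\bibitem{BM} R. Basu and M. Mj. First passage percolation on hyperbolic groups. {\it Adv. Math.} 408 (2022).

\bibitem{BT} I. Benjamini and R. Tessera. First passage percolation on a hyperbolic graph admits bi-infinite geodesics. {\it Electron. Commun. Probab.} 22 (2017).

\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. {\it J. Appl. Probab.} 22 (1985).

\bibitem{Choi} I. Choi. Acylindrically hyperbolic groups and counting problems. arXiv:2504.20985.

\bibitem{CD} J. T. Cox and R. Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. {\it Ann. Probab.} 9 (1981).

\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e. S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis. {\it Israel J. Math.} 118 (2000).

\bibitem{DH} M. Damron and J. Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. {\it Comm. Math. Phys.} 325 (2014).

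\bibitem{DY} L. Ding and W. Yang. Growth gaps and exponential genericity in acylindrically hyperbolic groups. arXiv:2607.25578.

\bibitem{Hutchcroft} T. Hutchcroft. Slightly supercritical percolation on nonamenable graphs II: growth and isoperimetry of infinite clusters. {\it Probab. Theory Related Fields} 188 (2024).

\bibitem{KS} H. Kesten and B. P. Stigum. A limit theorem for multidimensional Galton-Watson processes. {\it Ann. Math. Statist.} 37 (1966).

\bibitem{LN} C. Licea and C. M. Newman. Geodesics in two-dimensional first-passage percolation. {\it Ann. Probab.} 24 (1996).

\bibitem{LS} R. Lyons and O. Schramm. Indistinguishability of percolation clusters. {\it Ann. Probab.} 27 (1999).

\bibitem{Margulis} G. A. Margulis. Applications of ergodic theory to the investigation of manifolds of negative curvature. {\it Funct. Anal. Appl.} 3 (1969).

\bibitem{Nerman} O. Nerman. On the convergence of supercritical general (C-M-J) branching processes. {\it Z. Wahrsch. Verw. Gebiete} 57 (1981).

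\bibitem{Osin} D. Osin. Acylindrically hyperbolic groups. {\it Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{Roblin} T. Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. {\it M\'em. Soc. Math. Fr.} 95 (2003).

\bibitem{Schesler} E. Schesler. The relative exponential growth rate of subgroups of acylindrically hyperbolic groups. arXiv:1611.06393.

\bibitem{Sullivan} D. Sullivan. Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups. {\it Acta Math.} 153 (1984).

\end{thebibliography}

\end{document}
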